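\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}

\begin{document}

\title[Ergodic waves and harmonic chains]
{Ergodic waves with a transcendental dispersion relation are Gaussian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an ergodic stationary field on $\R^2$ with spectrum on a non-algebraic analytic curve is Gaussian, provided that the curve shares no arc with its translates and that the spectral measure vanishes on sets of dimension zero. No mixing is assumed, and no moments beyond the second. This classifies the ergodic stationary states of the harmonic chain with such spectral measures. It also gives a central limit theorem for deterministic solutions on a ring of $N$ particles, over times slightly longer than $N\log N$. The proof combines a bilinear restriction estimate, velocity averaging and the Ax--Schanuel theorem.
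\end{abstract}

\maketitle

\section{Introduction and main results}

Foia\c s and Str\u atil\u a \cite{FS} proved that an ergodic stationary process is Gaussian if its spectral measure is continuous and carried by a symmetrized Kronecker set (see also \cite{LPT}). Their proof uses the complete lack of additive relations in such sets. Our purpose is to obtain the same conclusion for stationary solutions of linear dispersive equations. Their spectrum is a curve, and a curve has additive relations in abundance.

The main example is the harmonic chain
\begin{equation}\label{chain}
\ddot q_n=-\sum_m J_{n-m}\,q_m,\qquad \Omega(k)=\sum_m J_me^{imk}\ge0,
\end{equation}
where $J$ is real, even and finitely supported. The chain has a Gaussian stationary state for each distribution of energy among its modes, and a basic question about it is whether there are any others besides almost periodic ones. The theory goes back to Lanford and Lebowitz \cite{LL}. Convergence to Gaussian states was proved by Dobrushin, Pellegrinotti, Suhov and Triolo \cite{DPST} and by Dudnikova, Komech and Spohn \cite{DKS}, under quantitative mixing conditions on the initial state. We shall assume only ergodicity and a condition on the covariance.

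Call a finite measure \emph{thick} if it vanishes on all sets of Hausdorff dimension zero. Absolutely continuous measures on a curve are thick. Let $\Gamma=-\Gamma\subset\R^2$ be a countable union of real analytic arcs such that
\begin{gather}
\text{none of the arcs is contained in an algebraic curve,}\label{h1}\\
\Gamma\cap(\Gamma+\eta)\ \text{is at most countable for every }\eta\ne0.\label{h2}
\end{gather}
Our main result is the following

\begin{theorem}\label{main}
Let $(T_x)_{x\in\R^2}$ be an ergodic probability preserving action. Then every real $u\in L^2$ whose spectral measure is thick and carried by $\Gamma$ is a centered Gaussian variable. In particular, $x\to u\circ T_x$ is a Gaussian field.
\end{theorem}

For \eqref{chain} we assume that
\begin{equation}\label{h3}
\operatorname{supp}J\ \text{generates }\Z,\quad \Omega\ \text{is not the square of a trigonometric polynomial}.
\end{equation}
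This includes the nearest neighbor chains $\Omega=m^2+2-2\cos k$, $m\ge0$.

\begin{theorem}\label{states}
Assume \eqref{h3}. Let $q_n(t)$ be a real random solution of \eqref{chain} of finite variance which is stationary and ergodic under $\Z\times\R$. If the spectral measure of $n\to q_n(0)$ is thick, then $q$ is Gaussian.
\end{theorem}

There is also a consequence for individual solutions.

\begin{theorem}\label{ring}
Assume \eqref{h3}. Let $k_j=2\pi j/N$ and
$$q_n(t)=\operatorname{Re}\sum_{j\in\Z/N\Z}a_j\,e^{i(k_jn-\sqrt{\Omega(k_j)}\,t)},$$
where the $a_j=a_j(N)$ are any complex numbers with $|a_j|^2\le C/N$ and $\frac12\sum|a_j|^2\to s^2$. Suppose that $T/(N\log N)\to\infty$, and let $(n,t)$ be uniformly distributed in $\Z/N\Z\times[0,T]$. Then, as $N\to\infty$, $q_n(t)$ converges in law to a centered Gaussian of variance $s^2$.
\end{theorem}

The classical route to such statements, as in Mazur and Montroll \cite{MM}, uses rational independence of the frequencies and lets $T\to\infty$ first. Our time scale is optimal up to the logarithm. Indeed, if $a_j=N^{-1/2}$ and $T=o(N)$, then $q_n(t)\to0$ in probability.

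Neither hypothesis on $\Gamma$ can simply be dropped. On a parabola, the limits of quadratic Weyl sums are ergodic fields with absolutely continuous spectrum and power tails (see Marklof \cite{M}). Kallenberg's line processes \cite{K} are a related example. If $\Gamma$ contains two translates of an arc, one can multiply a Gaussian field by an independent periodic one. Thickness, on the other hand, is a limitation of our proof, and the case of continuous spectral measures of dimension zero is not settled here.

The proof of Theorem~\ref{main} is by contradiction. In \S2 we use a variational argument to extract from a non-Gaussian field a factor whose centralizer is a Lie group. As in Ratner's work on horocycle flows \cite{R}, nearby orbits of this factor can separate only by drifting along the centralizer. In \S3 we use \eqref{h1} to find an abelian subgroup $A\supset\R^2$ along which every such drift is affine. The limiting argument that justifies this picture is given in \S4. It is based on the velocity averaging method of Golse, Lions, Perthame and Sentis \cite{GLPS}. It follows that, up to linear changes of variable, there are only $R^{o(1)}$ different orbit pieces of radius $R$. In \S5 we show that this is too few. The chain is treated in \S6, and two auxiliary propositions are proved in an appendix.

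\section{A factor whose centralizer is a Lie group}

We write $\langle f,g\rangle=\E f\bar g$ and $\|f\|=\|f\|_2$. Thick measures have no atoms. So, by removing small neighborhoods of finitely many points from finitely many arcs, we see that it suffices to prove Theorem~\ref{main} when
\begin{itemize}
\item $\Gamma=-\Gamma$ is a finite disjoint union of graphs $\xi_2=\gamma_i(\xi_1)$ over compact intervals, with $\gamma_i$ analytic and $\gamma_i''\ne0$;
\item $\gamma_i''(s)\ne\gamma_j''(t)$ whenever $i\ne j$ and $\gamma_i'(s)=\gamma_j'(t)$.
\end{itemize}
For the second property, note that infinitely many coincidences would make a piece of one arc a translate of a piece of another, contrary to \eqref{h2}.

Given an $\R^2$-system $X$, let $\cH=\cH(X)$ be the closed subspace of $L^2(X)$ consisting of the functions whose spectral measure is thick and carried by $\Gamma$. Let $\Pi$ be the orthogonal projection onto $\cH$. It commutes with passage to extensions and with conditional expectation onto factors.

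We shall need the following ergodic version of Zygmund's $L^4$ inequality \cite{Z}. Its dual form is in the spirit of the Schatten class restriction theorems of Frank and Sabin \cite{FrS}. The proof is in the appendix.

\begin{proposition}\label{bil}
There is a constant $C$, depending only on $\Gamma$, such that in every ergodic system and for finitely many $v_l,w_l\in\cH$,
\begin{equation}\label{2.1}
\Bigl\|\sum_l\bigl(v_l\bar w_l-\langle v_l,w_l\rangle\bigr)\Bigr\|\le C\Bigl\|\sum_l v_l\otimes\bar w_l\Bigr\|_{L^2(X\times X)}.
\end{equation}
Consequently
\begin{equation}\label{L4}
\|v\|_4\le C\|v\|,\qquad v\in\cH,
\end{equation}
and the operator $v\to\Pi(Gv)-(\E G)v$ on $\cH$ has Hilbert--Schmidt norm at most $C\|G\|$.
\end{proposition}

From now until the end of \S5 we assume that Theorem~\ref{main} is false.

\begin{proposition}\label{factor}
There is an ergodic system $(X,\mu)$, generated by the translates of a nonzero real vector $W=(w,z_1,\dots,z_n)\in\cH(X)^{n+1}$, and an $\e_0>0$ with the following property. If the two copies $W,W'$ in an ergodic self-joining satisfy $\|W'-W\|\le\e_0$, then the joining is the graph of an automorphism, and
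\begin{equation}\label{fin}
\|W'-W\|\le C\|Q(W'-W)\|.
\end{equation}
Here the $z_i$ are orthonormal and $Q$ projects each component onto their span.
\end{proposition}

\begin{proof}
We work with real elements of $\cH$. Put
$$\Psi_0(w)=\E\cos(w+\alpha)-e^{-\|w\|^2/2}\cos\alpha,\qquad \Psi(w)=e^{-\|w\|^2}\Psi_0(w).$$
In some ergodic system and for some $\alpha\in\R$ we have $m=\sup\Psi>0$. The gradient of $\Psi$ is
$$-e^{-\|w\|^2}\bigl(\Pi\sin(w+\alpha)-\la(w)w\bigr),\qquad \la(w)=\E\cos(w+\alpha)-3\Psi_0(w).$$
Where $\Psi\ge m/2$, the norm $\|w\|$ is bounded above and below. So for each $\delta>0$, Ekeland's principle \cite{E} gives such a point $w_0$ and a number $\la$ for which
$$F(w)=\Pi\sin(w+\alpha)-\la w$$
satisfies $\|F(w_0)\|\le\delta$, while $\E\cos(w_0+\alpha)-\la\ge m$. The constants below do not depend on $\delta$.

Let $S(w)v=\Pi(\cos(w+\alpha)v)$. This operator is self-adjoint. By \eqref{L4}, $F$ has derivative $S(w)-\la$, and $\|S(w)-S(w')\|\le C\|w-w'\|$. By Proposition~\ref{bil}, the spectrum of $S(w_0)-\la$ in $(-m/2,m/2)$ consists of a bounded number of eigenvalues, with the same bound in every ergodic extension. Pass to an extension in which this number is largest.

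Choose $\rho\in(m/8,m/4)$ and $g\ge1/C$, with $g<m/16$, so that $S(w_0)-\la$ has no spectrum within $2g$ of $\pm\rho$. For $w$ near $w_0$, the spectral projection $Q(w)$ of $S(w)-\la$ for $(-\rho,\rho)$ is a Lipschitz function of $w$. For small $\delta$, the contraction principle gives $w\in w_0+\ker Q(w_0)$ with $\|w-w_0\|\le C\delta$ and
$$(1-Q(w_0))(1-Q(w))F(w)=0.$$
Since $Q(w)$ is close to $Q(w_0)$, this means that $(1-Q(w))F(w)=0$. If $z_1,\dots,z_n$ is an orthonormal eigenbasis for the range of $Q=Q(w)$, we obtain the exact equations
\begin{equation}\label{closed}
\Pi\sin(w+\alpha)=\la w+\sum_i\alpha_iz_i,\qquad S(w)z_i=\la_iz_i,\qquad |\alpha_i|\le C\delta.
\end{equation}

Let $X$ be the factor generated by $W=(w,z_1,\dots,z_n)$. In every ergodic extension of $X$, the operators $S(w)-\la$ and $S(w)-\la_i$ are invertible on $\ker Q$, with inverses of norm at most $1/g$. To see this, join the extension ergodically over $X$ with the system chosen above, and use the maximality of the number of eigenvalues.

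In a self-joining, $W'$ also satisfies \eqref{closed}. Subtracting, we get
\begin{align*}
(S(w)-\la)(w'-w)&=\sum\alpha_i(z_i'-z_i)+O(\e_0\|w'-w\|),\\
(S(w)-\la_i)(z_i'-z_i)&=O(\|w'-w\|).
\end{align*}
Inverting on $\ker Q$ yields \eqref{fin} if $\delta$ and $\e_0$ are small.

Next put $w''=\E(w'|X)$, $v=w'-w''$ and $y_i=z_i'-\E(z_i'|X)$. Expand the equations for $W'$ about $w''$ and project onto $L^2(X)^\perp$. This gives
\begin{align*}
(S(w)-\la)v&=\sum\alpha_iy_i+O(\e_0\|v\|),\\
(S(w)-\la_i)y_i&=O(\|v\|+\e_0\|y_i\|).
\end{align*}
Hence $\|v\|\le C\delta\sum\|y_i\|$ and $\|y_i\|\le C\|v\|$, and so all of these vanish. Thus $W'$ is a function of the first coordinate. By symmetry, the joining is the graph of an automorphism.
\end{proof}

Let $\mathcal C$ be the group of automorphisms of $X$ that commute with $\R^2$. We regard them as unitary operators, with the strong topology.

\begin{lemma}\label{lie}
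$\mathcal C$ is a Lie group, and the sets $N_\e=\{c:\|cW-W\|\le\e\}$ form a base of neighborhoods of the identity. If $\fc$ is its Lie algebra, then $b\to bW$ is defined and injective on $\fc$, and
\begin{equation}\label{C1}
e^bW=W+bW+o(|b|).
\end{equation}
\end{lemma}

\begin{proof}
Let $\e$ be small. If $c\in N_\e$, then $cQc^{-1}=Q+O(\e)$, since the $z_i$ are components of $W$. Applying \eqref{fin} to $c^{-1}c'$, we get
$$\|c'W-cW\|\le C\|Q(c'W-cW)\|,\qquad c,c'\in N_\e.$$
So every sequence in $N_\e$ has a subsequence along which $cW$ converges. As $W$ generates $X$, the operators converge strongly, and the limit is an automorphism by Proposition~\ref{factor}. Thus the $N_\e$ are compact and form a base.

If $c,c^2,\dots,c^k\in N_\e$, then
$$\|c^kW-W\|\ge\Bigl\|\sum_{j<k}Qc^j(cW-W)\Bigr\|\ge C^{-1}k\|cW-W\|.$$
Hence $\mathcal C$ has no small subgroups, and it is a Lie group by the Gleason--Yamabe theorem \cite{MZ}. The same inequality shows that $s\to e^{sb}W$ is Lipschitz. So $W$ lies in the domain of every generator and is a $C^1$ vector. If $bW=0$, then $b=0$ because $W$ generates $X$.
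\end{proof}

The action of $\R^2$ identifies it with a central subalgebra of $\fc$.

\section{Derivations and the choice of an abelian subgroup}

For $b\in\fc$ let $\hat b$ be the self-adjoint generator of $e^{sb}$ on $\cH$. Note that $\hat b\ne0$ if $b\ne0$. Operator identities below are understood on the smooth vectors of $\cH$.

Let $A$ be an abelian subalgebra of $\fc$ containing $\R^2$, with a basis $e_1,\dots,e_d$ extending the standard one. The operators $\hat a$, $a\in A$, have a joint spectral resolution on $A^*\simeq\R^d$, to which ``a.e.'' refers. We call the spectral variable $\zeta$, and put $\xi=(\zeta_1,\zeta_2)\in\Gamma$. The spectral measure of $v$ is denoted by $\sigma_v$.

Let $\cR(A)$ be the ring of functions that, near each arc of $\Gamma$, are polynomials in $\zeta$ whose coefficients are real analytic functions of $\xi_1$. It contains $\xi_2-\gamma(\xi_1)$, where $\gamma=\gamma_i$ near the $i$th arc. The next result is also proved in the appendix.

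\begin{proposition}\label{pieces}
Up to a null set, $A^*$ is a countable disjoint union of Borel sets $Y$, each with an ideal $I_Y\subset\cR(A)$, such that the following hold. The elements of $I_Y$ vanish on $Y$, and all other elements of $\cR(A)$ are nonzero a.e. on $Y$. Near each $\zeta\in Y$, the zero set $Z_Y$ of $I_Y$ is an analytic manifold with normal space $N_\zeta=\{\nabla p(\zeta):p\in I_Y\}$.
\end{proposition}

We write $\Theta_\zeta=N_\zeta^\perp$ for the tangent space.

Call a linear map $D:A\to\fc$ a \emph{derivation} of $A$ if its values commute with $A$ and
\begin{equation}\label{der}
1_{\{p=0\}}\sum_j\partial_jp\;\widehat{De_j}=0\qquad\text{for all }p\in\cR(A).
\end{equation}
A \emph{biderivation} is a bilinear map that is a derivation in each variable. Call a linear map $\varphi:\R^2\to\fc$ \emph{tangent} if $\widehat{\varphi e_2}=\gamma'(\xi_1)\widehat{\varphi e_1}$. The restriction of a derivation to $\R^2$ is tangent.

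Suppose that a derivation $D$ takes its values in $A$. Then \eqref{der} says that the linear vector field $X_D$, whose flow is $e^{sD^T}$, preserves each $I_Y$. These ideals are finitely generated, so the flow locally preserves each $Z_Y$. Such derivations form a Lie algebra $\fh$. The following lemma is the only place where the full strength of \eqref{h1} is used.

\begin{lemma}\label{ax}
There are countably many open subarcs $\Lambda\subset\Gamma$, each with an analytic parameter $\tau$, with the following property. Let $D\in\fh$ and $\zeta\in Z_Y$, with $\xi$ not an endpoint of $\Gamma$. If $\xi$ lies in none of the $\Lambda$, then $X_D\xi=0$ at $\zeta$. If $\xi\in\Lambda$, then $\tau(e^{sD^T}\zeta)$ is affine in $s$ for small $s$, and its slope lies in a finite set that depends only on $\Lambda$ and $D$.
\end{lemma}

\begin{proof}
Consider the open subarcs having a regular parametrization $\phi(\tau)$ whose two coordinates are exponential polynomials. Cover their union by countably many of them; these are the $\Lambda$. The curve $\xi(s)=\xi(e^{sD^T}\zeta)$ is given by exponential polynomials and lies on $\Gamma$. This proves the first assertion.

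For the second, write $\xi(s)=\phi(f(s))$ and suppose that $f$ is not affine. Let $\nu_1,\dots,\nu_p$ and $\mu_1,\dots,\mu_q$ be bases of the groups generated by the exponents of $\xi(s)$ and of $\phi$. Then the functions $\nu_is$, $\mu_jf(s)$ are linearly independent over $\mathbb Q$ modulo constants. Ax's theorem \cite{A} says that $r$ analytic germs with this property, together with their exponentials, generate a field of transcendence degree at least $r+1$ over $\C$. So the compositum of
$$\C(s,e^{\nu_1s},\dots,e^{\nu_ps})\quad\text{and}\quad\C(f,e^{\mu_1f},\dots,e^{\mu_qf})$$
has transcendence degree at least $p+q+1$. But both fields contain $\xi_1(s)$ and $\xi_2(s)$, which are algebraically independent by \eqref{h1}. Hence the degree is at most $(p+1)+(q+1)-2$, a contradiction.

So $f$ is affine. By \eqref{h1}, $\phi$ has a nonzero exponent $\mu$. If $f'\ne0$, then $\mu f'$ is an eigenvalue of $D$.
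\end{proof}

\begin{proposition}\label{ambient}
One can choose $A$ so that
\begin{enumerate}
\item[(a)] $A$ has no nonzero biderivation;
\item[(b)] every derivation of $A$ takes its values in $A$;
\item[(c)] if $\eta\in A^*\otimes\C$, $0\ne v\in\cH$, and for all $p\in\cR(A)$ we have $\eta\cdot\nabla p=0$ $\sigma_v$-a.e. on $\{p=0\}$, then $\eta=0$;
\item[(d)] $\operatorname{ad}a$ is nilpotent on $\fc$ for every $a\in A$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with three remarks.

(i) If $D,D'$ are derivations, then $(a,a')\to[Da,D'a']$ is a biderivation. This follows by commuting \eqref{der} with $\widehat{D'a'}$, and likewise in the other variable.

For the other two remarks, suppose that $A'=A+\sum_yD_yA$ is abelian, where the $D_y$ are derivations of $A$. If $p\in\cR(A)$, then $q=\sum_j\partial_jp\,\widehat{D_ye_j}$ belongs to $\cR(A')$ and vanishes a.e. on $\{p=0\}$.

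(ii) If $\partial$ is a derivation of $A'$ that vanishes on $A$, then $\partial\circ D_y$ is a derivation of $A$. To see this, apply \eqref{der} for $\partial$ to $q$. In the same way, $\partial\circ\varphi$ is tangent whenever $\varphi:\R^2\to A'$ is.

(iii) Properties (c) and (d) pass from $A$ to $A'$. For (c), we first get $\eta|_A=0$. Using $q$, we then see that $\eta\circ D_y$ satisfies the hypothesis of (c) for $A$, so it vanishes too. For (d), let $\eta$ be a weight of $A'$ on $\fc\otimes\C$, with eigenvector $b$. Then $\eta|_A=0$, so $b$ commutes with $A$. Commuting \eqref{der} for $D_y$ with $\hat b$, we see that $\eta\circ D_y$ satisfies the hypothesis of (c) for any nonzero $v$ in the range of $\hat b$. So $\eta=0$.

Now choose $A$ of largest dimension subject to (c), (d) and
\begin{equation}\label{inj}
\text{every biderivation of $A$ that vanishes on $\R^2\times\R^2$ is zero.}
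\end{equation}
This is possible, since $\R^2$ has these properties.

By a \emph{$k$-family} we mean a multilinear map $\beta(y;a,a')$, $y\in(\R^2)^k$, which is a biderivation of $A$ for each $y$ and is tangent in each $y_i$ when $a,a'\in\R^2$. By \eqref{inj}, a nonzero $k$-family is nonzero on $(\R^2)^{k+2}$. Its values on basis vectors there have generators $(\gamma')^j\hat b$, $0\le j\le k+2$, for some $b\ne0$. These are linearly independent because the spectral measures have no atoms. So $k$ is bounded.

Suppose that (a) fails, and take a nonzero $k$-family with $k\ge0$ maximal. For $y\in(\R^2)^{k+1}$ put
$$D_ya=\beta(y_1,\dots,y_k;y_{k+1},a).$$
For fixed $y'$, the map $[D_ya,D_{y'}a']$ is a $(k+1)$-family by (i), so it vanishes. Hence $A'=A+\sum_yD_yA$ is abelian, and it satisfies (c) and (d).

We claim that $A'$ also satisfies \eqref{inj}. Let $\beta'$ be a biderivation of $A'$ that vanishes on $\R^2\times\R^2$. By \eqref{inj} for $A$, it vanishes on $A\times A$. By (ii), $\beta'(D_ya,a')$ and $\beta'(a,D_ya')$ are then $(k+1)$-families, so they vanish. By (ii) again, $\beta'(D_ya,D_{y'}a')$ is a $(k+1)$-family for each $y'$, so it vanishes too. This proves the claim.

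By maximality $A'=A$, that is, $D_y\in\fh$. Fix $y_1,\dots,y_k$, and let $D_1,D_2$ correspond to $y_{k+1}=e_1,e_2$. Then $X_{D_2}\xi_1=\gamma'(\xi_1)X_{D_1}\xi_1$ a.e. By Lemma~\ref{ax}, $\gamma'(\xi_1)$ takes only countably many values on the set where $X_{D_1}\xi_1\ne0$. So this set is null. It follows that $\beta$ vanishes on $(\R^2)^{k+2}$, a contradiction. This proves (a).

Finally, let $D$ be a derivation. By (i) and (a), $A'=A+DA$ is abelian. The argument just given, with (a) in place of the maximality of $k$, shows that $A'$ has no nonzero biderivation. By (iii) and maximality, $A'=A$, which is (b).
\end{proof}

We fix this $A\simeq\R^d$, and we let $H\subset GL(A)$ be the connected Lie group with Lie algebra $\fh$. By (c), the set $\{\zeta:\eta\in\Theta_\zeta\}$ is null for each $\eta\ne0$. By compactness of the unit sphere, for every $v\in\cH$,
\begin{equation}\label{nondeg}
\varpi_v(\kappa)=\sup_{|\eta|=1}\sigma_v\{\zeta:\operatorname{dist}(\eta,\Theta_\zeta)\le\kappa\}\to0\quad\text{as }\kappa\to0.
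\end{equation}

\section{Large scale comparison of two orbits}

We may take $X$ to be a compact metric space on which $A$ acts continuously \cite{Mac,V}. We denote the action by $T_a$. It is ergodic, since that of $\R^2$ is.

\begin{lemma}\label{graph}
There is an $\e_1>0$ such that every $A$-invariant, $A$-ergodic self-joining with $\|W'-W\|\le\e_1$ is the graph of some $e^b$, where $b$ commutes with $A$ and $|b|\approx\|W'-W\|$.
\end{lemma}

\begin{proof}
At least half of the $\R^2$-ergodic components are graphs of maps $e^b$ with $|b|\le C\e_1$. The flow $T_{se_j}\times T_{se_j}$ preserves the measure on the set of components, and it replaces $b$ by $b(s)=e^{\pm s\operatorname{ad}e_j}b$. By (d), this is a polynomial in $s$ of bounded degree.

Fix a ball $|b|\le r$ on which $\exp$ is injective. If $b(s)$ is not constant, then by the Remez inequality, only an $o(1)$ fraction of each of its visits to this ball is spent in $|b|\le C\e_1$, as $\e_1\to0$. By the ergodic theorem, the components with $|b|\le C\e_1$ and $[e_j,b]\ne0$ have measure $o(1)$.

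So a set of components of positive measure consists of graphs with $b$ commuting with $A$. Each of these is $A$-invariant, so the joining equals one of them. The size of $b$ is given by \eqref{C1}.
\end{proof}

By the ergodic theorem and Egorov's theorem, there is a set $\cG\subset X$ of measure at least $0.99$ on which
\begin{equation}\label{good}
R^{-d}\int\chi(a/R)f(T_a\om)\,da\to\E f\int\chi\quad\text{uniformly as }R\to\infty,
\end{equation}
for each continuous rapidly decreasing $\chi$ and each $f$ in a given countable subset of $L^1$. We also require that $a\to V(T_a\om)$ have its spectrum in $\operatorname{supp}\sigma_V$, and that smooth Fourier multipliers act on it as they do on $V$, for given countable families of $V\in\cH$ and of multipliers. Only countably many functions, which can be listed in advance, are used in this way below.

Take any sequences $\om_n,\om_n'\in\cG$, $R_n\to\infty$, and $L_n,L_n'\to I$ in $H$. For $V,V'$ in a countable dense subset of $\cH$, set
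$$\rho_n(a)=V'(T_{L_n'a}\om_n')\,\overline{V(T_{L_na}\om_n)}.$$
By \eqref{L4} and \eqref{good}, along a subsequence the functions $\rho_n(R_n\,\cdot)$ converge weakly in $L^2_{\rm loc}$, and the limits are bounded by $\|V\|\|V'\|$. So the limits have the form $\langle M(a)V',V\rangle$, where each $M(a)$ is a contraction of $\cH$. We call $M$ a \emph{limit field}.

\begin{lemma}\label{limit}
For a.e. $a$, $M(a)$ is the restriction to $\cH$ of the Markov operator of an $A$-ergodic self-joining. Moreover, for $V'\in\cH$ and a.e. $\zeta$, the spectral component $(M(a)V')(\zeta)$ is invariant under translations of $a$ by $N_\zeta$.
\end{lemma}

\begin{proof}
Let $\hat\psi\in C_0^\infty$ equal one near the origin, and put $\psi_r=r^{-d}\psi(\cdot/r)$. We claim that for every ball $B$,
\begin{equation}\label{strong}
\lim_{r\to\infty}\limsup_{n\to\infty}\bigl\|(\rho_n*\psi_r)(R_n\,\cdot)-\langle M(\cdot)V',V\rangle\bigr\|_{L^2(B)}=0.
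\end{equation}

Fix $\kappa>0$. By \eqref{L4}, up to an arbitrarily small error we may replace $V$ and $V'$ by the sums of their spectral projections $V_E,V_E'$ onto finitely many disjoint compact sets $E$. We take each $E$ inside one of the sets $Y$. We take it so small that the chords of $Z_Y$ near $E$ make an angle at most $\kappa$ with $\Theta_\zeta$, for all $\zeta\in E$.

For large $n$, the products coming from two different sets $E$ have spectrum at a fixed positive distance from the origin. Convolution with $\psi_r$ removes them when $r$ is large. The product $\rho_E$ coming from a single set $E$ has spectrum in the cone spanned by those chords, since $L_n^TE$ and $L_n'^TE$ lie in $Z_Y$.

Multiply by $\chi_n=\chi(\cdot/R_n)$, where $\hat\chi\in C_0^\infty$. For $K$ large and $|\eta|\ge K/R_n$, the Fourier transform of $\chi_n\rho_E$ vanishes at $\eta$ unless $\operatorname{dist}(\eta/|\eta|,\Theta_\zeta)\le2\kappa$ for all $\zeta\in E$. By the Cauchy--Schwarz inequality, \eqref{good} and \eqref{L4}, for large $n$,
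$$\int_{|\eta|\ge K/R_n}\Bigl|\sum_E\widehat{\chi_n\rho_E}\Bigr|^2\le C\varpi_V(2\kappa)\sum_E\frac{\|\chi_n\rho_E\|^2_{L^2(A)}}{\|V_E\|^2}\le C\varpi_V(2\kappa)R_n^d\|V'\|^2.$$
After rescaling, the part with $|\eta|\le K/R_n$ is precompact in $L^2_{\rm loc}$. Now \eqref{strong} follows from \eqref{nondeg}.

Consider a limit of the laws of $(a,T_{R_nL_na}\om_n,T_{R_nL_n'a}\om_n')$, with $a$ uniform in $B$. Conditionally on $a$, it is an $A$-invariant self-joining. By \eqref{strong}, the ergodic averages of $V'(\om')\overline{V(\om)}$ in this joining converge to $\langle M(a)V',V\rangle$. So almost every ergodic component has the operator $M(a)$.

For the last assertion, let $p\in I_Y$, and let $V,V'$ have compact spectrum in $Y$. For large $n$, the Fourier multiplier $p(-i\nabla)$, cut off away from these spectra, annihilates both $F=V(T_{L_na}\om_n)$ and $F'=V'(T_{L_n'a}\om_n')$. Hence, for Schwartz $\chi$,
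$$0=\int p(-i\nabla)(\chi_nF)\,\overline{F'}=\frac{-i}{R_n}\sum_j\int(\partial_j\chi)(a/R_n)\,\bigl[(\partial_jp)(-i\nabla)F\bigr]\overline{F'}\,da+O(R_n^{d-2}).$$
In the limit, $\sum_j\partial_{a_j}\langle M(a)V',(\partial_jp)V\rangle=0$. Since $M(a)$ commutes with $A$, this is the assertion.
\end{proof}

For a real $Z\in\cH^{n+1}$, let
$$d(a,Z)^2=\|W\|^2+\|Z\|^2-2\langle M(a)W,Z\rangle,\qquad e(a)=d(a,W).$$
Thus $d(a,Z)=\|W'-Z\|$ in the joining given by Lemma~\ref{limit}. Let $B_r\subset A$ be the ball of radius $r$ about the origin.

\begin{lemma}\label{linear}
There is a constant $C_0$ with the following property. Given $\ell\ge2$ and $\theta>0$, if $\e$ is small enough and a limit field satisfies $|B_1|^{-1}\int_{B_1}e^2\le\e^2$, then there are $b_0\in\fc$ commuting with $A$, and $D\in\fh$, such that $|b_0|+\|D\|\le C_0\e$ and
$$\int_{B_{2\ell}}d\bigl(a,W+(b_0+Da)W\bigr)^2\,da\le\theta^2\e^2.$$
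\end{lemma}

\begin{proof}
Put $f(a)=M(a)W-W$. Let $\pi$ be the orthogonal projection onto the finite dimensional space spanned by $W$ and $\fc W$. Then
\begin{equation}\label{cone}
\|f(a)\|\le e(a)\le C\|\pi f(a)\|.
\end{equation}
When $e(a)$ is small, this follows from Lemma~\ref{graph} and \eqref{C1}. Otherwise it follows from $\langle f,W\rangle=-e^2/2$.

\emph{Step 1: doubling.} The component $f(a)(\zeta)$ depends only on the projection $a_\zeta$ of $a$ onto $\Theta_\zeta$. Let $f_1$ be the part of $f$ where $|a_\zeta|\le1-\kappa$. Then $\int_{B_2}\|f_1\|^2\le C_\kappa\int_{B_1}\|f\|^2$. If $|a|\le1+\kappa$ and $|a_\zeta|>1-\kappa$, then $a/|a|$ is within $C\sqrt\kappa$ of $\Theta_\zeta$. So by \eqref{nondeg}, on $B_{1+\kappa}$ we have $\|\pi(f-f_1)\|\le o(1)\|f\|$ as $\kappa\to0$. For a small fixed $\kappa$, \eqref{cone} then gives $e\le C\|f_1\|$ on $B_{1+\kappa}$. Rescaling and iterating, we obtain
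$$\int_{B_{4\ell}}e^2\le C_\ell\int_{B_1}e^2.$$

\emph{Step 2: compactness.} Let $\chi\in C_0^\infty(B_{4\ell})$. The invariance along $N_\zeta$ gives
$$\operatorname{dist}(\eta,\Theta_\zeta)\,|\widehat{\chi f}(\eta)(\zeta)|\le|\widehat{f\nabla\chi}(\eta)(\zeta)|.$$
Hence for each unit vector $z$ in the range of $\pi$,
$$|\langle\widehat{\chi f}(\eta),z\rangle|\le\varpi_z(\kappa)^{1/2}\|\widehat{\chi f}(\eta)\|+(\kappa|\eta|)^{-1}\|\widehat{f\nabla\chi}(\eta)\|.$$
So the functions $\pi f/\e$ form a precompact set in $L^2(B_{2\ell})$.

\emph{Step 3: linearization.} Consider a sequence of limit fields with $\e\to0$. Pass to a subsequence along which $\pi f/\e$ converges in $L^2(B_{2\ell})$. By \eqref{cone}, $e^2/\e^2$ is uniformly integrable. Therefore the set where $e>\sqrt\e$ contributes $o(\e^2)$ to $\int e^2$, and it has measure $o(\e)$. Off this set, $M(a)=\exp(\e b_\e(a))$, where $b_\e(a)$ commutes with $A$. Put $b_\e=0$ on the set. By \eqref{C1}, $b_\e$ converges in $L^2(B_{2\ell})$ to some $b$ with $\|b\|_{L^2(B_1)}\le C$, and
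$$\int_{B_{2\ell}}d(a,W+\e b(a)W)^2\,da=o(\e^2).$$

For a smooth vector $V'$, we have $(M(a)-1)V'/\e\to b(a)V'$ in $L^1$. So $(b(a)V')(\zeta)$ is invariant along $N_\zeta$. This says that the differential of any mollification of $b$ is a derivation at every point. Its Hessian is then a biderivation. By Proposition~\ref{ambient}, $b$ is affine, with linear part in $\fh$. Its coefficients are bounded independently of $\ell$ and $\theta$. The lemma follows by contradiction.
\end{proof}

Write $U_{\om,L}(a)=W(T_{La}\om)$, and let $\|F\|_r^2$ denote the average of $|F|^2$ over $B_r$.

\begin{proposition}\label{step}
Given $\ell\ge2$, for all small $\e>0$ there are $r_0$ and a neighborhood $\cU$ of $I$ in $H$ with the following property. Suppose that $\om,\om'\in\cG$, $L,L'\in\cU$, $r\ge r_0$ and $\|U_{\om',L'}-U_{\om,L}\|_r\le\e$. Then there are $b_0\in\fc$ and $D\in\fh$, with $|b_0|+\|D\|\le C_0\e$, such that
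$$\bigl\|U_{\om',L'e^{-D/r}}(a)-(W+b_0W)(T_{La}\om)\bigr\|_{\ell r}\le\e/8.$$
\end{proposition}

\begin{proof}
If not, take a sequence of counterexamples with $r\to\infty$ and $L,L'\to I$. Apply Lemma~\ref{linear}, with $\theta$ small, to a limit field of this sequence. Far out in the sequence we get
$$\bigl\|U_{\om',L'}(a)-\bigl(W+b_0W+(Da/r)W\bigr)(T_{La}\om)\bigr\|_{2\ell r}\le C\theta\e.$$
Substitute $e^{-D/r}a$ for $a$. On $B_{\ell r}$ this moves $a$ by $-Da/r+o(1)$, which is $O(\ell\e)$. By the fundamental theorem of calculus, the resulting change in $W(T_{La}\om)$ cancels the term $(Da/r)W$. The remaining errors are $O(\ell\e)$ times averaged moduli of continuity, at distance $O(\ell\e)$, of the functions $bW$ along the orbit, where $b$ runs over a basis of $\fc$. Approximating these functions in $L^2(X)$ by continuous ones and using \eqref{good}, we see that the errors are $o(\e)$ as $\e\to0$. This is a contradiction.
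\end{proof}

\section{Counting orbits: proof of Theorem~\ref{main}}

We first single out a part of $w$. Since the spectral measure of $w$ is thick, we can find $\alpha\in(0,1)$ and a compact set $E$, contained in one $Y$ and lying over the interior of one arc, such that $V=1_Ew$ is nonzero and
\begin{equation}\label{frost}
\sigma_V\{|\xi-\xi_0|\le\delta\}\le C\delta^\alpha\quad\text{for all }\xi_0,\ \delta.
\end{equation}
Apply Lemma~\ref{ax} to a basis of $\fh$. After shrinking $E$, we obtain a regular parametrization $\xi=\phi(\tau)$ such that
\begin{equation}\label{shift}
\tau(L^T\zeta)=\tau(\zeta)+c(L),\qquad \zeta\in E,
\end{equation}
for $L\in H$ near $I$. Here $c(L)\to0$ as $L\to I$. If $E$ lies over the complement of the arcs $\Lambda$, then $c=0$.

Choose a set $\cG_1$ of measure at least $0.99$ on which \eqref{good} holds, and on which the analogous averages of $|V|^2$ over $\R^2$ also converge uniformly. Then choose $\cG$, including the indicator of $\cG_1$ among the functions in \eqref{good}.

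\subsection*{There are few orbit pieces}
Let $R=r_0\ell^j$. We claim that a subset of $\cG$ of measure at least $1/2$ can be divided into at most $C_{\e,r_0}K^j$ classes, with an $L(\om)\in\cU$ attached to each point, so that
$$\|U_{\om,L(\om)}-U_{\om',L(\om')}\|_R\le\e$$
within each class. Here $K$ is independent of $\ell$ and $\e$.

For $j=0$, take $L=I$ and use the separability of $L^2(B_{r_0})$. To pass from $j$ to $j+1$, fix one point $\om$ in each class and apply Proposition~\ref{step} to each member $\om'$. Replace $L(\om')$ by $L(\om')e^{-D/R}$. Then subdivide the class according to the position of $b_0W$, to within $\e/8$. As $|b_0|\le C_0\e$, this produces at most $K$ subclasses. The total change in $L$ over all steps is $O(\e/r_0)$, so $L$ stays as close to $I$ as we like if $r_0$ is large. This proves the claim.

Now fix $\ell$ so large that
\begin{equation}\label{kappa}
\kappa=\log K/\log\ell<\alpha.
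\end{equation}
Two independent points lie in the same class with probability at least $cR^{-\kappa}$. Put
$$F_L(\om,\om';a)=|W(T_a\om)-W(T_{La}\om')|^2+|V(T_a\om)-V(T_{La}\om')|^2.$$
Given $\theta>0$, take $\e$ small and $r_0$ large. For two points in the same class, take $L=L(\om')L(\om)^{-1}$ and round it to a maximal $\e/R$-separated subset $\mathcal L_R$ of $\cU$. Then the average of $F_L$ over $B_{R/2}$ is at most $\theta^2$. Here the rounding is controlled by \eqref{good} for the derivatives of $W$. The term involving $V$ is controlled by approximating $V$ in $L^2$ by a finite linear combination of translates of $w$.

Thus, if $\mathcal M_L\subset\cG\times\cG$ is the set of pairs for which this average is at most $\theta^2$, we have
\begin{equation}\label{many}
\sum_{L\in\mathcal L_R}(\mu\times\mu)(\mathcal M_L)\ge cR^{-\kappa}.
\end{equation}

\subsection*{Passing from $A$ to $\R^2$}
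Let $\mathcal F_L$ be the set of pairs in $\cG_1\times\cG_1$ for which $F_L$ has average at most $C\theta^2$ over each ball $B_r$, $r\le R/4$, and also over the disc of radius $R/4$ in $\R^2$. Suppose that $(\om,\om')\in\mathcal M_L$. By the Hardy--Littlewood maximal theorem and Fubini's theorem, $(T_a\om,T_{La}\om')\in\mathcal F_L$ for at least half of the points $a\in B_{R/4}$. These maps preserve $\mu\times\mu$. So \eqref{many} also holds for the sets $\mathcal F_L$.

These sets have bounded overlap. To see this, fix a small $t_0>0$. Suppose that $(\om,\om')\in\mathcal F_L\cap\mathcal F_{L'}$, where $L'-L=\Delta/r$ with $\|\Delta\|=t_0$ and $r\le R/4$. Then $\|U_{\om',L'}-U_{\om',L}\|_r\le C\theta$. On the other hand, $r$ is large because $\cU$ is small. So by \eqref{good} and \eqref{C1},
$$\|U_{\om',L'}-U_{\om',L}\|_r^2=\frac1{|B_1|}\int_{B_1}\|W\circ T_{\Delta a}-W\|^2\,da+o(1)\ge ct_0^2.$$
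This is impossible if $\theta$ is small. Hence $\|L-L'\|\le4t_0/R$, and the overlap is bounded independently of $R$. We conclude that
\begin{equation}\label{lower}
(\mu\times\mu)\Bigl(\bigcup_{L\in\mathcal L_R}\mathcal F_L\Bigr)\ge cR^{-\kappa}.
\end{equation}

\subsection*{An upper bound}
Let $0\le\chi\in C_0^\infty(\R^2)$ be nonzero and supported in $|x|\le1/4$. For small real $c$, put $V_{x,c}=e^{ix\cdot\phi(\tau+c)}V$ and
$$h(c)=R^{-2}\int_{\R^2}\chi(x/R)\,V(T_x\om)\,\overline{V_{x,c}(\om')}\,dx.$$
By \eqref{shift}, $V\circ T_{Lx}=V_{x,c(L)}$. So, if $\theta$ is small, $\sup_c|h(c)|$ is bounded below by a positive constant on the set in \eqref{lower}.

Let $\sigma$ be the distribution of $\tau$ under $\sigma_V$, and put
$$g(c)=\iint(1+R|\tau-\tau'-c|)^{-2}\,d\sigma(\tau)\,d\sigma(\tau').$$
By the spectral theorem, $\E|h(c)|^2+R^{-2}\E|h'(c)|^2\le Cg(c)$. Both $h(c)$ and $h'(c)$ lie in $\cH\otimes\cH$. So \eqref{L4} in each variable and Minkowski's inequality give
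$$\E|h(c)|^4+R^{-4}\E|h'(c)|^4\le Cg(c)^2.$$
Now $\int g\le C/R$, and $\sup g\le CR^{-\alpha}$ by \eqref{frost}. Therefore
$$\E\sup_c|h|^4\le C\,\E\int\bigl(|h|^4+|h|^3|h'|\bigr)\,dc\le CR\int g^2\le CR^{-\alpha}.$$
By Chebyshev's inequality and \eqref{kappa}, this contradicts \eqref{lower} as $R\to\infty$. The proof of Theorem~\ref{main} is complete. \qed

\section{Harmonic chains}

\begin{proof}[Proof of Theorem~\ref{states}]
The space-time spectral measure of $q$ is thick, and it is carried by
$$\Gamma=\{(k,\nu):\ \nu^2=\Omega(k)>0,\ |k|<\pi\}.$$
A nonconstant trigonometric polynomial is not an algebraic function, so \eqref{h1} holds. If \eqref{h2} failed, then on some interval we would have
$$\Omega(k+\eta_1)=\Omega(k)\pm2\eta_2\sqrt{\Omega(k)}+\eta_2^2,\qquad |\eta_1|<2\pi.$$
If $\eta_2\ne0$, this makes $\Omega$ the square of a trigonometric polynomial. If $\eta_2=0$, it makes $\eta_1$ a nonzero period of $\Omega$. Both are excluded by \eqref{h3}.

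Suspend the $\Z\times\R$-system to an ergodic $\R^2$-system, with the extra coordinate $s\in[0,1)$. The function $u=e^{isk}q_0(0)$, defined by the spectral theorem, is real and has the same spectral measure as $q$. The field it generates satisfies $u(n-s,t)=q_n(t)$. By Theorem~\ref{main}, this field is Gaussian. Its spectral measure is continuous, so it is weakly mixing, and hence it is independent of the rotation factor $s$. Therefore $q_n(t)$ and $u(n,t)$ have the same law as processes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ring}]
Write $\nu=\sqrt\Omega$. The function $\nu$ is affine on no interval. By Parseval's identity in $n$, at the cost of a small $L^2$ error we may discard the modes near the finitely many points where $\nu=0$ or $\nu''=0$. We may also discard those near $k=\pi$.

The laws of the fields $q_{n+\,\cdot}(t+\cdot)$ are tight. Any limit is a stationary solution of \eqref{chain} with an absolutely continuous spatial spectral measure. We shall show that almost every ergodic component has the same spectral measure as the limit itself. By Theorem~\ref{states}, the components are then Gaussian with a common covariance, which proves the result.

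Let $\psi$ be smooth and supported in a short interval on which $\nu''\ne0$, and put
$$u=\sum_j\psi(k_j)a_je^{i(k_jn-\nu(k_j)t)}.$$
This is obtained from $q$ by convolution with a fixed integrable kernel on $\Z\times\R$. Consider the part of $|u|^2$ with spatial frequencies $k_h$, $0<|h|\le\delta N$. For indices in the support of $\psi$,
$$|\nu(k_{j+h})-\nu(k_j)-\nu(k_{j'+h})+\nu(k_{j'})|\ge c|h||j-j'|/N^2.$$
Majorize the time average by a smooth one. Then the mean square of this part is at most
$$\frac C{N^2}\sum_{0<|h|\le\delta N}\ \sum_{j,j'}\Bigl(1+\frac{T|h||j-j'|}{N^2}\Bigr)^{-2}\le C\Bigl(\delta+\frac{N\log N}T\Bigr).$$
The part with $h=0$ is a constant.

Taking $\delta=1$, we see that the fourth moments are bounded. So the variances converge, and the limiting variance is $s^2$ up to the discarded modes. Letting $\delta\to0$ after $N\to\infty$, we see that the spatial ergodic average of $|u|^2$ in the limit is not random. This holds for every $\psi$, so almost all ergodic components have the same spectral measure.
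\end{proof}

\section{Appendix: Proof of the auxiliary propositions}

\subsection*{Proof of Proposition~\ref{bil}}
We may assume that all the $v_l$ have spectrum in one arc $\Gamma_i$ and all the $w_l$ in one arc $\Gamma_j$. For an interval $I$, let $v_I$ be the spectral projection of $v$ onto the part of its arc with slope in $I$. Put
$$\mathbf c_{IJ}=\sum_lv_{l,I}\otimes\overline{w_{l,J}},\qquad m_{IJ}=\sum_lv_{l,I}\overline{w_{l,J}}.$$

Suppose first that $|I|=|J|\approx\operatorname{dist}(I,J)$. We claim that
\begin{equation}\label{whit}
\|m_{IJ}\|\le C\|\mathbf c_{IJ}\|.
\end{equation}
This inequality is unchanged by linear changes of variable in $\R^2$. After a shear and a vertical dilation, we may therefore assume that the two ranges of slopes are bounded and at distance at least one from each other. Then any translates of the $R^{-1}$-neighborhoods of the two arcs meet in a set of area $O(R^{-2})$. Let $\hat\chi\in C_0^\infty$ with $\chi\ne0$, and put
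$$F(x,y)=\chi(x/R)\chi(y/R)\,\mathbf c_{IJ}(T_x\om,T_y\om).$$
By Plancherel's theorem and the Cauchy--Schwarz inequality,
$$R^{-2}\int|F(x,x)|^2\,dx\le CR^{-4}\iint|F(x,y)|^2\,dx\,dy.$$
Letting $R\to\infty$ for a typical $\om$ and using the pointwise ergodic theorem, we get \eqref{whit}.

Now use a Whitney decomposition of the set of pairs of distinct slopes. By \eqref{h2} and analyticity, the map $(\xi,\xi')\to\xi-\xi'$ on $\Gamma\times\Gamma$ has finite fibers over the points $\eta\ne0$. Since the map is subanalytic and $\Gamma$ is compact, their cardinalities are bounded. So the spectra of the $m_{IJ}$ have bounded overlap. By \eqref{whit}, their sum converges in $L^2$ to a function of mean zero whose norm is bounded by the right side of \eqref{2.1}.

It remains to consider the remainder $r_\delta=\sum m_{IJ}$, summed over equal or adjacent dyadic intervals of length $\delta$. It converges in $L^1$ as $\delta\to0$. If $i=j$, its spectrum lies in $|\eta|\le C\delta$. So the limit is invariant, hence constant. This proves \eqref{2.1} for $i=j$, and \eqref{L4} follows.

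If $i\ne j$, then because $\gamma_i''\ne\gamma_j''$ at points of equal slope, the spectra of the terms of $r_\delta$ have bounded overlap. By \eqref{L4}, the contribution of each $l$ to $r_\delta$ has squared norm at most $C\sum\|v_{l,I}\|^2\|w_{l,J}\|^2$. This tends to zero since the spectral measures have no atoms. So \eqref{2.1} holds in all cases. The Hilbert--Schmidt bound follows by pairing with $G$. \qed

\subsection*{Proof of Proposition~\ref{pieces}}
Work over one arc. There $\cR(A)=\mathcal O[\zeta_2,\dots,\zeta_d]$, where $\mathcal O$ is the ring of functions analytic near a compact interval. The ring $\mathcal O$ is a principal ideal domain, so $\cR(A)$ is Noetherian.

Given a set of positive measure, choose an ideal $I$ that is maximal among those whose zero set meets it in positive measure. Let $Y$ be this intersection. By maximality, every $p\notin I$ is nonzero a.e. on $Y$. Hence $I$ is prime. Also $I\cap\mathcal O=0$, since the distribution of $\xi_1$ has no atoms.

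Apply the Jacobian criterion over the fraction field of $\mathcal O$, which has characteristic zero. It gives $p_1,\dots,p_r\in I$ and $q\notin I$ such that $qI\subset(p_1,\dots,p_r)$, and such that the $\nabla p_j$ are independent at the zeros of $I$ where $q\ne0$. Remove the null set $\{q=0\}$ from $Y$. What is left has the required properties. Countably many such sets exhaust the measure. \qed

\end{document}
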